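\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{assump}{Assumption}
\renewcommand{\theassump}{A-\arabic{assump}}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bfe}{\mathbf{e}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\title[Density of states of a planar random hopping model]
{Divergence of the Density of States at the Band Center
for Two-Dimensional Random Hopping Models}
\author{Claude}
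\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be a random matrix indexed by $\Z^2\times\{1,\dots,n\}$, with
independent centered complex Gaussian entries and a periodic variance
profile of finite range. Let $f$ be the Stieltjes transform of the
density of states of
$H=\left(\begin{smallmatrix}0&Y\\ Y^*&0\end{smallmatrix}\right)$.
Gade and Wegner predicted that in dimension two the density of states of
such an operator diverges at zero energy, however weak the disorder. We
prove that
$$
\im f(i\eta)\ \ge\ \eta^{-\delta}\qquad\text{for all small }\eta>0,
$$
with an explicit $\delta>0$, whenever the winding vector of $Y$ stays
away from $\Z^2$. This covers the nearest-neighbor model on the square
lattice for every odd number $n$ of orbitals, including $n=1$, and on the
honeycomb lattice when $3$ does not divide $n$. In particular the Wegner
estimate fails at zero energy for these models.

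\medskip
\noindent{\sc R\'esum\'e.}
Nous \'etudions un op\'erateur chiral sur $\Z^2$ dont les coefficients
sont gaussiens complexes et ind\'ependants, avec un profil de variance
p\'eriodique de port\'ee finie. Lorsque son vecteur d'enroulement reste
\`a distance de $\Z^2$, nous montrons que la transform\'ee de Stieltjes
de la densit\'e d'\'etats diverge en z\'ero au moins comme une puissance.
Cela \'etablit pour ces mod\`eles la divergence pr\'edite par Gade et
Wegner.
\end{abstract}

\maketitle

\section{Introduction}

Place $n$ orbitals on each vertex of the square lattice, and on each edge
an independent $n\times n$ matrix with i.i.d.\ centered complex Gaussian
entries. The lattice being bipartite, the resulting Hermitian operator
has the form
\begin{equation}\label{eq:H}
H=\begin{pmatrix}0&Y\\ Y^*&0\end{pmatrix},
\end{equation}
where $Y$ has independent entries and a periodic variance profile. This
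is the random hopping (or sublattice) model. Its density of states $\nu$
is the symmetrized limiting distribution of the singular values of $Y$.
We are interested in the behavior of $\nu$ at the origin, that is, at the
hard edge of the Gram matrix $YY^*$.

When $n\to\infty$, the rescaled measure $\nu$ tends to the semicircle
law, as in Wegner's orbital model \cite{Weg79}, and nothing special
happens at the origin. For fixed $n$, an on-site random potential with a
bounded density would force $\nu$ to have a bounded density, by the
Wegner estimate \cite{Weg81}. The operator \eqref{eq:H} is expected to
behave very differently. From a renormalization group analysis, in which
$1/n$ measures the strength of the disorder, Gade and Wegner
\cite{GW91,Gad93} predicted that its density of states diverges like
\begin{equation}\label{eq:gade}
|E|^{-1}\exp\big(-\mathrm{const}\cdot\big|\log|E|\big|^{x}\big),
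\qquad E\to0,
\end{equation}
with $x=1/2$. Motrunich, Damle and Huse \cite{MDH02} related the problem
heuristically to the energy of defects in a random dimer model, and
corrected the exponent to $x=2/3$ (see also Mudry, Ryu and Furusaki
\cite{MRF03}). The divergence is not expected for every profile, since
the same symmetry class contains insulators \cite{MDH02,KOPM12}.

On the mathematical side, the one-dimensional counterpart of
\eqref{eq:gade} is Dyson's singularity \cite{Dys53}, which was
established for general weights by Kotowski and Vir\'ag \cite{KV17}. In
higher dimensions, Klopp and Nakamura \cite{KN03} obtained a Wegner
estimate for random hopping models away from zero energy. To our
knowledge, it has not been shown that the density of states of the model
above is unbounded, for any value of $n$.

We prove here that it diverges at least like a power. Denote by $f$ the
Stieltjes transform of $\nu$. For every odd $n$ and every
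$\delta<(64\pi n^2+2)^{-1}$, we obtain
$$
\im f(i\eta)=\int\frac{\eta}{E^2+\eta^2}\,\nu(dE)\ \ge\ \eta^{-\delta}
\qquad\text{for all small }\eta>0 .
$$
This is a special case of a result which holds for every periodic profile
of finite range. Insulators are excluded by a single hypothesis: the
winding vector of $Y$ stays away from $\Z^2$. For chiral chains, the
winding number is known to be an integer when zero energy is localized
(Mondragon-Shem et al.\ \cite{MHSP14}, Graf and Shapiro \cite{GS18}). In
the plane, our theorem shows that a bounded density of states already
forces integer values. We do not obtain the full asymptotics
\eqref{eq:gade}.

The proof works with a random assignment problem, whose density of
unmatched sites is exactly $\eta\im f(i\eta)$. To produce unmatched sites
one needs very cheap alternating paths. The main new estimate,
Lemma~\ref{lem:split}, says that a cheap path crossing an annulus can be
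cut at a \emph{typical} site of the annulus, with a loss in probability
that does not depend on the scale. A union bound over the crossing point
would lose a power of the scale.

Section~\ref{sec:results} describes the model and the assignment problem,
and states Theorems~\ref{th:identity} and~\ref{th:main}. The first one is
a tool and is proved in Section~\ref{sec:identity}. The second one is our
main result and is proved in Section~\ref{sec:main}.
Section~\ref{sec:further} treats the usual lattices, the integrated
density of states and some non-Gaussian entries.

\section{Divergence of the Stieltjes Transform}\label{sec:results}

\subsection{Notations and Assumptions}
Fix integers $n,r\ge1$ and let $N>2r$. The elements of the torus
$(\Z/N\Z)^2$ are called \emph{cells}. Let $A$ and $B$ be two disjoint
copies of $(\Z/N\Z)^2\times\{1,\dots,n\}$, of cardinality $m=nN^2$. Their
elements are called \emph{sites}, and $[p]$ denotes the cell of a site
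$p$. The letters $a$ and $b$ always stand for elements of $A$ and of $B$.
We study the $m\times m$ matrix $Y$ with entries
$$
Y_{ab}=\sqrt{s_{ab}}\;X_{ab}.
$$

\begin{assump}\label{A1}
The $X_{ab}$ are independent circular complex Gaussian variables with
$\E X_{ab}=0$ and $\E|X_{ab}|^2=1$.
\end{assump}

\begin{assump}\label{A2}
There are numbers $\sigma^2_{ij}(v)\ge0$, independent of $N$ and indexed
by $1\le i,j\le n$ and $v\in\Z^2$, which vanish for $|v|_\infty>r$ and
satisfy
$$
s_{ab}=\sigma^2_{ij}(v)\qquad\text{if } a=(x,i),\ b=(x+v,j),\
|v|_\infty\le r .
$$
In this case we write $v_{ab}=v$. All the other $s_{ab}$ are zero.
\end{assump}

Our exponent depends only on the support of the profile. With $|\cdot|$
the Euclidean norm, set
$$
\Theta=\sum_{i,j,v}|v|^2\,1_{\{\sigma^2_{ij}(v)>0\}},
\qquad \delta_0=\frac1{16\pi\Theta+2}.
$$

Let $\nu_N$ be the expected empirical distribution of the eigenvalues of
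the matrix \eqref{eq:H}. Its $k$th moment does not depend on $N$ once
$N>2rk$, and is at most $(Ck)^{k/2}$. Hence $\nu_N$ converges weakly to a
probability measure $\nu$, the \emph{density of states}. Denote by $f_N$
and $f$ the Stieltjes transforms of $\nu_N$ and $\nu$. For $\eta>0$, let
$Q=(YY^*+\eta^2I)^{-1}$ and
\begin{align}
\rho_N(\eta)&=\eta\im f_N(i\eta)=\frac{\eta^2}{m}\,\E\Tr Q,
\label{eq:rho}\\
\omega_N(\eta)&=\frac1{N^2}\sum_{a,b:\,s_{ab}>0}v_{ab}\,
\re\E\big[\overline{Y_{ab}}\,(QY)_{ab}\big]\ \in\R^2.\label{eq:omega}
\end{align}

\begin{rem}[on the winding vector]
We call $\omega_N(\eta)$ the \emph{winding vector}. Since
$Y^*Q\to Y^{-1}$ as $\eta\to0$ for invertible $Y$, it is a regularized
trace per cell of $Y^{-1}[Y,x]$, where $x$ is the position operator. This
is the real-space formula for winding numbers (compare \cite{MHSP14}).
For a deterministic periodic matrix it gives the winding number of the
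determinant of the symbol in one momentum, averaged over the other.
\end{rem}

\subsection{An assignment problem}\label{sec:network}
Add a vertex $o$ to $A\cup B$, and form a directed network with two kinds
of arcs:
\begin{itemize}
\item[-] the \emph{lattice arcs} $e=(a,b)$ with $s_{ab}>0$, for which we
set $s_e=s_{ab}$;
\item[-] the \emph{outer arcs} $e=(a,o)$ and $e=(o,b)$, for which we set
$s_e=\eta$.
\end{itemize}
Let $(\xi_e)$ be independent exponential variables of mean one. The cost
of $e$ is
$$
c_e=\log(\xi_e/s_e).
$$
A \emph{configuration} is a set of arcs covering each site exactly once.
Equivalently, it is a nonnegative integer flow with divergence $1_A-1_B$.
A site covered by an outer arc is called a \emph{monomer}. We denote by
$F$ the least total cost of a configuration and by $M$ the minimizer.

In the \emph{residual graph} of a configuration, every arc $e$ may be
traversed forward, with length $c_e$. The arcs of the configuration may
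also be traversed backward, with length $-c_e$. Let
$d(p,q)\in\R\cup\{+\infty\}$ be the least length of a simple path from
$p$ to $q$ in the residual graph of $M$. For a set $R$ of vertices, let
$d(R,q)=\min_{p\in R}d(p,q)$. We write $\partial_e=\partial/\partial c_e$.
The following facts are classical (see \cite{AMO93}).

\begin{prop}\label{prop:flows}
In this network, and in any subnetwork that contains a configuration:
\begin{enumerate}
\item The residual graph of an optimal configuration has no closed walk
of negative length. In particular, $d$ satisfies the triangle inequality
and $d(p,q)+d(q,p)\ge0$.
\item One has $d(p,q)=F_{pq}-F$, where $F_{pq}$ is the least cost of a
nonnegative integer flow with divergence $1_A-1_B+1_p-1_q$. As a function
of the costs, $d(R,q)$ is therefore either Lipschitz or identically
$+\infty$.
\item For almost all costs, $M$ and the shortest simple path from $R$ to
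$q$ (if there is one) are unique and locally constant. The derivative
$\partial_ed(R,q)$ equals $1$ if this path traverses $e$ forward, $-1$ if
it traverses $e$ backward, and $0$ otherwise.
\end{enumerate}
\end{prop}

\begin{proof}
Adding a simple residual cycle or path to $M$ gives a nonnegative integer
flow. Conversely, a flow as in (2) differs from $M$ by a residual path
from $p$ to $q$ and by residual cycles. This gives (1) and the formula in
(2). The network is acyclic, so $F$ and $F_{pq}$ are minima of finitely
many linear forms. Finally, (3) holds as soon as the costs are linearly
independent over $\mathbb Q$.
\end{proof}

\subsection{Statement of the results}

\begin{theo}\label{th:identity}
Under (\ref{A1}), for any variances $s_{ab}\ge0$ and any $\eta>0$,
\begin{equation}\label{eq:identity}
\PP\big((a,o)\in M\big)=\eta^2\,\E Q_{aa},\qquad
\PP\big((a,b)\in M\big)=\re\E\big[\overline{Y_{ab}}\,(QY)_{ab}\big].
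\end{equation}
\end{theo}

Under (\ref{A2}), the expected number of monomers in a cell is thus
$2n\rho_N(\eta)$, and
$\omega_N(\eta)=N^{-2}\,\E\sum_{(a,b)\in M}v_{ab}$.

\begin{theo}\label{th:main}
Suppose that (\ref{A1}) and (\ref{A2}) hold, and let $\theta>0$ and
$\delta<\delta_0$. There exists $\eta_0>0$ such that, for all
$0<\eta\le\eta_0$ and all $N\ge1/\eta$,
$$
\dist\big(\omega_N(\eta),\Z^2\big)\ge\theta
\qquad\Longrightarrow\qquad
\im f_N(i\eta)\ge\eta^{-\delta}.
$$
\end{theo}

\begin{rem}[on the hypotheses]
The condition on $\omega_N$ cannot be dropped. If
$\sigma^2_{ij}(v)=1_{\{v=0\}}$, then $Y$ is a direct sum of Ginibre
matrices and $\im f(i\eta)\to0$. Randomness is needed as well. On the
honeycomb lattice with all hoppings equal to one, the winding vector is
$(\frac13,\frac13)$ and the density of states vanishes at zero.
\end{rem}

A symmetry of the profile often determines the winding vector.

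\begin{coro}\label{co:sym}
Suppose that (\ref{A1}) and (\ref{A2}) hold with
$\sigma^2_{ij}(v)=\sigma^2(v)$. Suppose that $\sigma^2$ is invariant
under an affine bijection $v\mapsto Uv+w$ of $\Z^2$ which has a unique
fixed point $v_*\in\R^2$, and that $nv_*\notin\Z^2$. Then for every
$\delta<\delta_0$,
$$
\im f(i\eta)\ge\eta^{-\delta}\qquad\text{for all small enough }\eta>0.
$$
\end{coro}

\begin{proof}[Proof of Corollary \ref{co:sym}]
The law of $Y$ is preserved by the map which acts by $x\mapsto Ux$ on the
cells of $A$ and by $y\mapsto Uy+w$ on the cells of $B$. The weights of
the vectors $v_{ab}$ in \eqref{eq:omega} add up to
$N^{-2}\E\Tr Y^*QY=n(1-\rho_N)$. Hence
$\omega_N=U\omega_N+n(1-\rho_N)w$, that is, $\omega_N=n(1-\rho_N)v_*$.
Let $\eta$ be small and $N\ge1/\eta$. If we had
$\rho_N(\eta)<\eta^{1-\delta}$, then Theorem~\ref{th:main} would apply
with $\theta=\frac12\dist(nv_*,\Z^2)$ and give a contradiction. Thus
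$\im f_N(i\eta)\ge\eta^{-\delta}$, and we let $N\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{th:identity}}\label{sec:identity}

Given $Y$, let $\psi\in\mathbb C^A$ be a centered circular Gaussian
vector with covariance $\eta Q$. We shall prove that
\begin{equation}\label{eq:law}
\big(\exp(-d(o,a))\big)_{a\in A}\quad\text{has the same law as}\quad
\big(|\psi_a|^2\big)_{a\in A},
\end{equation}
by writing both densities as the same sum over trees. The parametrization
of an assignment problem by its shortest path tree is also used by
Mordant \cite{Mor26}, and the combinatorics of such trees is studied in
\cite{CSS26}.

For $u\in(0,\infty)^A$, put $u_o=1$ and
$$
w_{pb}=s_{pb}u_p\quad(p\in A\cup\{o\}),\qquad
\ell_b=\sum_{p}w_{pb}=\eta+\sum_as_{ab}u_a .
$$
Define a weighted multigraph on $A\cup\{o\}$ as follows. For each $a$
there is an unlabeled edge $\{a,o\}$ of weight $\eta u_a$. For each $b$
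and each pair $\{p,p'\}$ there is an edge labeled $b$, of weight
$w_{pb}w_{p'b}/(\eta\ell_b)$. Let $\mathcal S(u)$ be the total weight of
the spanning trees that use each label at most once, and let
\begin{equation}\label{eq:mu}
\mu(du)=\mathcal S(u)\,\exp\Big(-\eta\sum_au_a\Big)
\prod_b\frac{\eta}{\ell_b}\ \prod_a\frac{du_a}{u_a}.
\end{equation}

\subsection{The law of the Gaussian vector}
Let $y_b$ be the columns of $Y$. The density of $\psi$ is
$$
\pi^{-m}\exp(-\eta|\psi|^2)\;
\E\Big[\det\Big(\eta I+\eta^{-1}\sum_by_by_b^*\Big)
\prod_b\exp\big(-|y_b^*\psi|^2/\eta\big)\Big].
$$
Set $u_a=|\psi_a|^2$ and $S_b=\diag(s_{ab})_{a\in A}$. The weight
$\exp(-|y_b^*\psi|^2/\eta)$ has mean $\eta/\ell_b$. After normalization,
these weights turn the $y_b$ into independent Gaussian vectors with
covariances $S_b-S_b\psi\psi^*S_b/\ell_b$. Under this new law, the vector
$z_b=\eta^{-1/2}\diag(\bar\psi)\,y_b$ has covariance
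\begin{equation}\label{eq:cov}
\frac1\eta\Big(w_{ab}1_{\{a=a'\}}-\frac{w_{ab}w_{a'b}}{\ell_b}\Big)_{a,a'}
=\sum_{\{p,p'\}}\frac{w_{pb}w_{p'b}}{\eta\ell_b}\,
(\bfe_p-\bfe_{p'})(\bfe_p-\bfe_{p'})^T,
\end{equation}
where $(\bfe_a)$ is the canonical basis and $\bfe_o=0$. Moreover,
$$
\prod_au_a\ \det\Big(\eta I+\eta^{-1}\sum_by_by_b^*\Big)
=\det\Big(\sum_a\eta u_a\,\bfe_a\bfe_a^T+\sum_bz_bz_b^*\Big).
$$
Expand the right-hand side by the Cauchy--Binet formula. Each term is the
squared modulus of a determinant, hence a Hermitian form in each $z_b$
that it contains. By \eqref{eq:cov}, its mean is obtained by replacing
each $z_b$ with a vector $\bfe_p-\bfe_{p'}$ and summing with the weights
of the multigraph. A family of $m$ such vectors has determinant $\pm1$ if
the corresponding edges form a spanning tree, and $0$ otherwise. The mean
of the right-hand side is therefore $\mathcal S(u)$. Integrating over the
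phases of $\psi$ shows that $(|\psi_a|^2)_a$ has law $\mu$. In
particular, $\mu$ has total mass one.

\subsection{The law of the distances}
Let $\mathcal T$ be the set of spanning trees of the network in which
every $b$ either has degree two or is a leaf attached to $o$. For
$T\in\mathcal T$, define $\phi^T$ by $\phi_o=0$ and
$\phi_p-\phi_q=c_{(p,q)}$ for $(p,q)\in T$. Call $T$ \emph{feasible} if
$\phi_p-\phi_q\le c_{(p,q)}$ for all arcs.

Almost surely, the shortest paths from $o$ form a spanning tree. We claim
that it belongs to $\mathcal T$. If $(o,b)\in M$, then $d(o,b)=c_{(o,b)}$
by Proposition~\ref{prop:flows}(1), and the only residual step out of $b$
leads to $o$. So $b$ is a leaf attached to $o$. If $(a,b)\in M$, then
$b\to a$ is the only step out of $b$ and the only step into $a$. So $b$
has degree two. This tree is feasible, with $\phi=-d(o,\cdot)$.
Consequently the law of the left-hand side of \eqref{eq:law} is dominated
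by the measure
$$
\mu'=\sum_{T\in\mathcal T}
\PP\big(T\text{ is feasible},\ (\exp\phi^T_a)_{a\in A}\in\cdot\,\big).
$$

Let us compute $\mu'$. Put $u_a=\exp\phi_a$, $u_b=\exp(-\phi_b)$, and
$x_e=s_eu_pu_q$ for $e=(p,q)$. At the point $\phi_p-\phi_q$, the cost
$c_e$ has density $x_e\exp(-x_e)$ and upper tail $\exp(-x_e)$. The linear
map $(c_e)_{e\in T}\mapsto\phi^T$ has determinant $\pm1$. Hence
$$
\PP(T\text{ is feasible},\ \phi^T\in d\phi)=\prod_{e\in T}x_e\
\exp\Big(-\eta\sum_au_a-\sum_b\ell_bu_b\Big)
\prod_{p\in A\cup B}\frac{du_p}{u_p}.
$$
The integral over $u_b$ gives $\eta/\ell_b$ when $b$ is a leaf, and
$w_{pb}w_{p'b}/\ell_b^2$ when $b$ has neighbors $p$ and $p'$. Now erase
the leaves $b$, and replace every other $b$ by an edge labeled $b$
between its two neighbors. This is a bijection from $\mathcal T$ onto the
trees of nonzero weight counted by $\mathcal S(u)$, so that $\mu'=\mu$. A
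probability measure dominated by the probability measure $\mu$ is equal
to it, and \eqref{eq:law} follows.

\subsection{Proof of the identities (\ref{eq:identity})}
Fix $a$, write $\xi=\xi_{(a,o)}$, and let $F'\le+\infty$ be the least
cost of a configuration avoiding $(a,o)$. Then
$F=\min(F_{oa}+c_{(a,o)},F')$, and neither $F_{oa}$ nor $F'$ depends on
$\xi$. By Proposition~\ref{prop:flows}(2),
$$
\eta\exp(-d(o,a))=\min(\xi,t),\qquad\text{where }t=\eta\exp(F'-F_{oa}),
$$
and almost surely $(a,o)\in M$ if and only if $\xi<t$. For fixed $t$ one
has $\E\min(\xi,t)=\PP(\xi<t)$. Together with \eqref{eq:law}, this gives
$\PP((a,o)\in M)=\eta\,\E|\psi_a|^2=\eta^2\E Q_{aa}$.

Next, consider $\Gamma=\E\log\det(YY^*+\eta^2I)+\E F$. Its derivative in
$\log\eta$ is $2\eta^2\E\Tr Q$ minus the expected number of monomers.
There are as many monomers in $A$ as in $B$, so this derivative vanishes.
As $\eta\to\infty$ all sites become monomers, and
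$\Gamma\to2m\,\E\log\xi$ by monotone convergence. Thus $\Gamma$ does not
depend on the variances either. Differentiating it in $\log s_{ab}$ gives
the second identity. \qed

\section{Proof of Theorem \ref{th:main}}\label{sec:main}

If $\Theta=0$, then $\omega_N=0$ and there is nothing to prove. Otherwise
$\Theta\ge1$. Fix $\eps$ and define
$$
\kappa=\frac1{2\pi\Theta},\qquad 0<\eps<\frac{\kappa}{10},\qquad
L=\big\lceil\eta^{-2/(4+\kappa-6\eps)}\big\rceil,\qquad K=20\log L .
$$
Below, $C$ denotes positive constants which depend only on the profile,
$\theta$ and $\eps$. We take $\eta$ small in terms of the same data.
Since $N\ge1/\eta\ge L^2/4$, all the regions that we use may be regarded
as subsets of $\Z^2$. We assume that
$\dist(\omega_N(\eta),\Z^2)\ge\theta$, and we shall prove that
$\rho=\rho_N(\eta)$ satisfies
\begin{equation}\label{eq:goal}
\rho\ \ge\ L^{-2-(1+2\eps)\kappa/4}.
\end{equation}
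This is enough, because $\im f_N(i\eta)=\rho/\eta$ and
$$
\frac{4+(1+2\eps)\kappa/2}{4+\kappa-6\eps}\
\xrightarrow[\eps\to0]{}\ 1-\frac{\kappa}{8+2\kappa}=1-\delta_0 .
$$
In proving \eqref{eq:goal} we may assume that $\rho\le L^{-2-\kappa/4}$.

Let $\Lambda_k$ be the set of sites whose cell lies in $[-k,k]^2$, and
let $A_k=A\cap\Lambda_k$ and $B_k=B\cap\Lambda_k$. Denote by $\G$ the
event that $M$ has no monomer in $\Lambda_{3L}$ and that $|c_e|\le K$ for
every arc with an end in $\Lambda_{4L}$. By Theorem~\ref{th:identity} and
a union bound,
\begin{equation}\label{eq:G}
\PP(\G^c)\le CL^{-\kappa/4}.
\end{equation}
The \emph{restricted network} is obtained by deleting the outer arcs of
all the sites of $\Lambda_{2L}$. It contains a configuration because
$\PP(\G)>0$. We denote by $M_0$ its optimal configuration and by $d_0$
its residual distance.

On $\G$ we have $M_0=M$, hence $d_0\ge d$. Every site can be joined to
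$o$, and from $o$, by at most two residual steps: use either its own
outer arc or that of its partner in $M$. With
Proposition~\ref{prop:flows}(1), we deduce that on $\G$,
\begin{align}
d_0(p,q)\ge d(p,q)&\ge-4K&&\text{for }p,q\in\Lambda_{3L+r}\cup\{o\},
\label{eq:lower}\\
d_0(p,o)&\le2K&&\text{for }p\in\Lambda_{3L+r}\setminus\Lambda_{3L}.
\label{eq:upper}
\end{align}

The argument has three steps.
\begin{enumerate}
\item The hypothesis on $\omega_N$ implies that, with probability bounded
below, some path from $\Lambda_L$ to $o$ has length $O(\log L)$
(Section~\ref{sec:step1}).
\item Cutting this path many times at typical sites, we find that two
typical sites are at distance at most $3\eps\log L$ with probability at
least $(\log L)^{-C}$ (Section~\ref{sec:step2}).
\item A change of measure makes this distance negative enough to create a
pair of monomers (Section~\ref{sec:step3}).
\end{enumerate}

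\subsection{Step 1: a non-integer winding vector gives a cheap path}
\label{sec:step1}

The mechanism is that a matching which depends locally on the costs must
carry an integer flux. This is in the spirit of the Lieb--Schultz--Mattis
theorem \cite{LSM61}. Height function obstructions to finitely dependent
tilings are studied by Chandgotia and Thorat \cite{CT26}. We need an
approximate statement which is uniform in the range of dependence.

\begin{lemma}\label{lem:path}
One has $\PP\big(d_0(\Lambda_L,o)\le6K\big)\ge1/C$.
\end{lemma}

\begin{proof}
Let $\beta=\PP(d_0(\Lambda_L,o)\le6K)+2\PP(\G^c)$. By \eqref{eq:G}, it
suffices to show that $\beta\ge1/C$. We write $Z\doteq Z'$ when
$\PP(Z\ne Z')\le C\beta$.

Attach the arcs $(a,b)$ and $(a,o)$ to the cell $[a]$, and the arc
$(o,b)$ to the cell $[b]$. Say that a discrete random variable $Z$ is
\emph{localized} in a set $S$ of cells if $Z\doteq Z'$, where $Z'$ is
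computed after resampling the costs attached to the cells outside $S$.
Equivalently, $Z\doteq Z''$ for some function $Z''$ of the costs attached
to $S$ (take for $Z''$ the most likely value given these costs). If $Z$
is localized in $S$ and in $S'$, then it is localized in $S\cap S'$, as
one sees by resampling twice.

\smallskip
\emph{The arcs of $M$ that cover $\Lambda_L$ are localized in
$[-4L,4L]^2$.} Resample outside this square, and denote by $M'$, $d'$,
$\G'$ the new objects. Suppose that $\G\cap\G'$ holds, and that $M$ and
$M'$ cover some $p\in\Lambda_L$ by different arcs. Starting from $p$,
leave each site of $A$ along its arc of $M'$, and each site of $B$
backward along its arc of $M$. We follow in this way a component of
$M\triangle M'$. The resulting path is residual for $M$, and its reversal
is residual for $M'$.

If the path closed up inside $\Lambda_{3L}$, it would form a cycle of
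length zero by Proposition~\ref{prop:flows}(1). This has probability
zero. As there is no monomer in $\Lambda_{3L}$, the path reaches a first
site $q\in\Lambda_{3L+r}\setminus\Lambda_{3L}$. Its length up to $q$ is
at most $-d'(q,p)\le4K$ by \eqref{eq:lower}. Then \eqref{eq:upper} gives
$d_0(p,o)\le6K$. So $M$ and $M'$ differ on $\Lambda_L$ with probability
at most $\beta$.

\smallskip
\emph{The flux through a segment depends only on its ends.} For each
lattice arc $(a,b)\in M$, send a unit of flow from $[a]$ to $[b]$ along
the grid of cells, first horizontally and then vertically. The total flow
is integer-valued and bounded by $C$. It is divergence-free at every cell
without monomers. Let $W(k,l)$ be the flow entering the row
$\Z\times\{1\}$ from below through the cells $(i,1)$, $k\le i<l$. By
Theorem~\ref{th:identity} and translation invariance,
$\E W(k,l)=(l-k)\,\omega$, where $\omega$ is the second coordinate of
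$\omega_N(\eta)$.

Let $t_0=20L$ and $t_0\le l-k\le4t_0$, and consider the rectangle
$[k,l-1]\times[1,t_0]$. Covering its bottom side by boundedly many
translates of $\Lambda_L$, we see that $W(k,l)$ is localized within
distance $5L$ of that side. The rectangle contains no monomer with
probability at least $1-C\beta$, and then $W(k,l)$ equals the flow
leaving through the three other sides. So $W(k,l)$ is also localized
within distance $5L$ of these sides. It is therefore localized in the two
squares of radius $5L$ centered at $(k,0)$ and $(l,0)$.

Let $\zeta_k$ be the family of costs attached to the square centered at
$(k,0)$, translated to the origin. We have found integer-valued functions
$g_t$ with $|g_t|\le Ct_0$ such that
$$
W(k,k+t)\doteq g_t(\zeta_k,\zeta_{k+t}),\qquad t_0\le t\le4t_0 .
$$

\smallskip
\emph{The mean flux is nearly an integer.} Let
$\zeta,\zeta',\zeta'',\zeta'''$ be independent copies of $\zeta_0$. Since
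$W$ is additive, we have for $t,t'\in[t_0,2t_0]$
\begin{equation}\label{eq:cocycle}
g_t(\zeta,\zeta')+g_{t'}(\zeta',\zeta'')\doteq g_{t+t'}(\zeta,\zeta'').
\end{equation}
Exchange $t$ and $t'$ and subtract. The function $g=g_t-g_{t'}$ then
satisfies
$g(\zeta,\zeta')\doteq g(\zeta',\zeta'')\doteq g(\zeta'',\zeta''')$. The
first and last variables are independent. Hence
$g(\zeta,\zeta')\doteq\iota(t,t')$ for a deterministic integer
$\iota(t,t')$.

We may assume that $\beta$ is smaller than a suitable constant. Then a
relation between these integers which holds with probability $1-C\beta$
is exact. This gives $\iota(t,t')+\iota(t',t'')=\iota(t,t'')$. Comparing
\eqref{eq:cocycle} for the pairs $(t+1,t')$ and $(t,t'+1)$ also gives
$\iota(t+1,t)=\iota(t'+1,t')$. It follows that
$\iota(2t_0,t_0)\in t_0\Z$. Taking expectations,
$$
t_0\,\omega=\E(g_{2t_0}-g_{t_0})(\zeta,\zeta')+O(\beta t_0)
=\iota(2t_0,t_0)+O(\beta t_0).
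$$
Thus $\dist(\omega,\Z)\le C\beta$. The first coordinate is treated in the
same way, so that $\theta\le C\beta$.
\end{proof}

\subsection{Step 2: cutting a path at a typical site}\label{sec:step2}

Let $j_*=\lceil400/\eps\rceil+1$, and let $k_j=L+jL/(2j_*)$ for
$0\le j\le j_*$. In the next two lemmas we fix $j<j_*$ and a nonempty set
$R\subset\Lambda_{k_j}$, and we write $k=k_{j+1}$ and $D=d_0(R,o)$. We
assume that $D$ is finite, since Lemma~\ref{lem:split} is trivial
otherwise. Define
$$
\chi(p)=\min\Big(1,\frac{(|[p]|_\infty-k_j)_+}{k-k_j-r}\Big),\qquad
\chi(o)=1,\qquad \alpha_{(p,q)}=\chi(q)-\chi(p).
$$
Then $|\alpha_e|\le C/L$. In the restricted network, $\alpha_e$ vanishes
unless $e$ is a lattice arc whose tail, denoted by $a_e$, lies in $A_k$.
All sums over $e$ below run over these arcs. Telescoping along the
shortest path from $R$ to $o$, Proposition~\ref{prop:flows}(3) gives
\begin{equation}\label{eq:one}
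\sum_e\alpha_e\,\partial_eD=1\qquad\text{almost surely.}
\end{equation}

In dimension two, $\sum_e\alpha_e^2$ is bounded. Deterministic
perturbations of small energy are a familiar way to bound fluctuations
from below, as in Newman and Piza \cite{NP95}. Here we let the
perturbation depend on the distance function itself. This is affordable
because shortest paths form a forest, which removes the cross terms in
the Skorokhod isometry (for the Gaussian form of this isometry, see
\cite[Section~1.3]{Nua06}).

\begin{lemma}\label{lem:ibp}
Let $\varphi$ be either $d_0(R,\cdot)$ or $d_0(\cdot,o)$. Let $h$ be a
smooth function with $|h|,|h'|\le C$ which vanishes on $[t,+\infty]$. For
every interval $I$ of length at most one,
$$
\Big|\E\Big[1_I(D)\sum_e\alpha_e\,h(\varphi(a_e))\,\partial_eD\Big]\Big|
\le C\Big(\frac1{L^2}\sum_{a\in A_k}\PP(\varphi(a)\le t)\Big)^{1/4}.
$$
\end{lemma}

\begin{proof}
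The functions $U_e=\alpha_eh(\varphi(a_e))$ and
$\Phi=\int_{-\infty}^D1_I(x)\,dx$ are bounded and Lipschitz in the costs,
and $|\Phi|\le1$. The cost $c_e$ has density $\xi_e\exp(-\xi_e)$, where
$\xi_e=s_e\exp c_e$. The adjoint of $\partial_e$ is therefore
$\partial_e^*=\xi_e-1-\partial_e$, and the expectation to be estimated
equals
$$
\E\sum_eU_e\,\partial_e\Phi=\E\Big[\Phi\sum_e\partial^*_eU_e\Big].
$$
Since
$\partial_{e'}\partial_e^*-\partial_e^*\partial_{e'}=\xi_e1_{\{e=e'\}}$,
we have
\begin{equation}\label{eq:skorokhod}
\E\Big(\sum_e\partial^*_eU_e\Big)^2=\sum_e\E\big[\xi_eU_e^2\big]
+\sum_{e,e'}\E\big[\partial_{e'}U_e\;\partial_eU_{e'}\big].
\end{equation}
This holds first for smooth $U$, and then for bounded Lipschitz $U$ by
mollification.

We claim that the terms with $e\ne e'$ vanish. Take
$\varphi=d_0(R,\cdot)$, and let $\gamma(a)$ be the shortest path from $R$
to $a$. If $\partial_{e'}U_e\ne0$, then $e'$ lies on $\gamma(a_e)$. By
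uniqueness of shortest paths, $\gamma(a_{e'})$ is then an initial segment
of $\gamma(a_e)$. If $\partial_eU_{e'}\ne0$ as well, the converse holds,
and so $a_e=a_{e'}$. Both $e$ and $e'$ are then arcs of the simple path
$\gamma(a_e)$ which touch its last vertex, whence $e=e'$. For
$\varphi=d_0(\cdot,o)$ the argument is the same, with final segments.

By the Cauchy--Schwarz inequality, \eqref{eq:skorokhod} is therefore at
most
$$
C\sum_e\alpha_e^2\,\E\big[(1+\xi_e)1_{\{\varphi(a_e)\le t\}}\big]
\le\frac C{L^2}\sum_{a\in A_k}\PP(\varphi(a)\le t)^{1/2}.
$$
Since $|A_k|\le CL^2$, the same inequality now gives the result.
\end{proof}

\begin{lemma}\label{lem:split}
For all real numbers $\lambda$ and $t$,
$$
\PP(\lambda\le D\le\lambda+1)\le C\big(\pi_1^{1/4}+\pi_2^{1/4}\big),
$$
where
$$
\pi_1=\frac1{L^2}\sum_{a\in A_k}\PP\big(d_0(R,a)\le t+1\big),\qquad
\pi_2=\frac1{L^2}\sum_{a\in A_k}\PP\big(d_0(a,o)\le\lambda-t+1\big).
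$$
\end{lemma}

\begin{proof}
Fix a smooth function $h$ equal to $1$ on $(-\infty,0]$ and to $0$ on
$[1,+\infty]$. For $\tau\in I=[\lambda,\lambda+1]$, put
$h_\tau(x)=1-h(\tau-t-x)$. The functions $h_\tau$ and
$\partial_\tau h_\tau$ vanish on $[\lambda-t+1,+\infty]$.

If $\partial_eD\ne0$, then $a_e$ lies on the shortest path from $R$ to
$o$, so that $d_0(R,a_e)+d_0(a_e,o)=D$. On the event $\{D\in I\}$ we
therefore have, for such an arc,
\begin{align*}
1&=h\big(d_0(R,a_e)-t\big)+h_D\big(d_0(a_e,o)\big)\\
&=h\big(d_0(R,a_e)-t\big)+h_\lambda\big(d_0(a_e,o)\big)
+\int_I1_{(\tau,\lambda+1]}(D)\,
(\partial_\tau h_\tau)\big(d_0(a_e,o)\big)\,d\tau .
\end{align*}
Multiply by $1_I(D)\,\alpha_e\,\partial_eD$, sum over $e$ and take
expectations. By \eqref{eq:one}, the left-hand side becomes
$\PP(D\in I)$. Lemma~\ref{lem:ibp} bounds the first term on the right by
$C\pi_1^{1/4}$. It bounds the second term, and the integrand of the third
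for each $\tau$, by $C\pi_2^{1/4}$.
\end{proof}

The path of Step 1 has length $O(\log L)$, and by \eqref{eq:lower} no
piece of it is much shorter than $-\log L$. If we cut it sufficiently
many times, one of the pieces must be short.

\begin{coro}\label{co:typical}
One has
$$
\frac1{L^4}\sum_{b\in B_{2L}}\ \sum_{a\in A_{3L/2}}
\PP\big(d_0(b,a)\le3\eps\log L\big)\ \ge\ (\log L)^{-C}.
$$
\end{coro}

\begin{proof}
Put $\Delta=\eps\log L$ and $\lambda_j=11K-(j-1)\Delta$, so that
$\lambda_{j_*}<-4K$. Let
\begin{align*}
P_j&=\frac1{L^2}\sum_{a\in A_{k_j}}\PP\big(d_0(a,o)\le\lambda_j\big),\\
\Pi&=L^{-\kappa/4}+\frac1{L^4}\sum_{a',a\in A_{3L/2}}
\PP\big(d_0(a',a)\le\Delta+2\big).
\end{align*}
By \eqref{eq:G} and \eqref{eq:lower}, $P_{j_*}\le C\Pi$.

Let $1\le j<j_*$ and $a'\in A_{k_j}$. Cover $[-4K,\lambda_j]$ by at most
$16K$ intervals $[\lambda,\lambda+1]$ with $\lambda\le\lambda_j$. Apply
Lemma~\ref{lem:split} to each of them, with $R=\{a'\}$ and $t=\Delta+1$.
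The event $\{d_0(a',o)<-4K\}$ is contained in $\G^c$. Averaging over $a'$
with Jensen's inequality, we get
$$
P_j\le CK\big(\Pi^{1/4}+P_{j+1}^{1/4}\big).
$$
Proceed likewise with $j=0$, $R=\Lambda_L$, $t=-4K-2$ and the interval
$[-4K,6K]$. Here $\pi_1\le C\PP(\G^c)$ and $\pi_2\le P_1$, so that
Lemma~\ref{lem:path} yields
$$
1\le CK\big(\Pi^{1/4}+P_1^{1/4}\big).
$$
As $\Pi\le C$, a downward induction on $j$ gives
$P_j\le CK^2\,\Pi^{4^{j-j_*}}$, and then $1\le CK^2\,\Pi^{4^{-j_*}}$.
Thus $\Pi\ge(\log L)^{-C}$, and the term $L^{-\kappa/4}$ in $\Pi$ is
negligible.

It remains to replace $a'$ by a site of $B$. The configuration $M_0$
matches $a'$ to a neighbor $b\in B_{2L}$, and
$d_0(b,a)\le d_0(a',a)-c_{(a',b)}$. Each lattice arc has cost less than
$-\Delta$ with probability at most $CL^{-\eps}$. Hence
$$
\PP\big(d_0(a',a)\le\Delta+2\big)\le CL^{-\eps}
+\sum_{b:\,s_{a'b}>0}\PP\big(d_0(b,a)\le3\Delta\big),
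$$
and we conclude by summing over $a'$ and $a$.
\end{proof}

\subsection{Step 3: creating a pair of monomers}\label{sec:step3}

We first shift the costs by the gradient of a logarithm, as in the
McBryan--Spencer bound \cite{MS77}. Fix $a\in A_{3L/2}$ and $b\in B_{2L}$
with $|[a]-[b]|\ge L^{1-\eps}$. Define
$$
\vartheta(p)=\kappa\log_+\frac{L^{1-\eps}}{10r+|[p]-[a]|},\qquad
\vartheta(o)=0,\qquad \tau_{(p,q)}=\vartheta(p)-\vartheta(q).
$$
In the restricted network, $\tau_e$ vanishes on the outer arcs, and
$|\tau_e|\le1/4$. Consider a lattice arc with displacement $v$ whose tail
lies in the cell $[a]+x$, with $x\ne0$. For this arc,
$|\tau_e|\le\kappa|v\cdot x|/|x|^2+C/|x|^2$, and $\tau_e=0$ if $|x|>L$.
Therefore
\begin{equation}\label{eq:energy}
\sum_e\tau_e^2\le\pi\Theta\kappa^2\log L+C=\frac\kappa2\log L+C,\qquad
\sum_e|\tau_e|^3\le C .
\end{equation}

Replacing each $c_e$ by $c_e+\tau_e$ adds the same constant to the cost
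of every configuration. It therefore leaves $M_0$ unchanged, and it
decreases $d_0(b,a)$ by
$\vartheta(a)-\vartheta(b)\ge(\kappa-2\eps)\log L$. Let $Z$ be the
density of the law of the shifted costs with respect to the original law,
and let
$$
\mathcal F_{ba}=\big\{d_0(b,a)\le-(\kappa-5\eps)\log L\big\}.
$$
By H\"older's inequality,
$$
\PP\big(d_0(b,a)\le3\eps\log L\big)\le\E\big[Z1_{\mathcal F_{ba}}\big]
\le\PP(\mathcal F_{ba})^{\frac\eps{1+\eps}}
\big(\E Z^{1+\eps}\big)^{\frac1{1+\eps}}.
$$
The shift multiplies $\xi_e$ by $\exp\tau_e$. A direct computation and
\eqref{eq:energy} give
\begin{align*}
\log\E Z^{1+\eps}
&=\sum_e\log\frac{\exp(-(1+\eps)\tau_e)}{1+(1+\eps)(\exp(-\tau_e)-1)}\\
&\le\sum_e\Big(\frac{\eps(1+\eps)}2\,\tau_e^2+C|\tau_e|^3\Big)
\le\eps(1+\eps)\frac\kappa4\log L+C .
\end{align*}
Consequently,
$$
\PP(\mathcal F_{ba})\ge C^{-1}L^{-(1+\eps)\kappa/4}\
\PP\big(d_0(b,a)\le3\eps\log L\big)^{1+1/\eps}.
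$$
The pairs with $|[a]-[b]|<L^{1-\eps}$ contribute at most $CL^{-2\eps}$ to
the average in Corollary~\ref{co:typical}. By Jensen's inequality, we
obtain
\begin{equation}\label{eq:average}
\frac1{L^4}\sum_{b\in B_{2L}}\ \sum_{a\in A_{3L/2}}\PP(\mathcal F_{ba})
\ \ge\ (\log L)^{-C}L^{-(1+\eps)\kappa/4}.
\end{equation}

We now put back the deleted arcs. Let $a_*$ minimize $\xi_{(a,o)}$ over
$A_{3L/2}$, and let $b_*$ minimize $\xi_{(o,b)}$ over $B_{2L}$. These two
sites are uniformly distributed. The two sites, the two minimal values
and the function $d_0$ are mutually independent. With probability at
least $1/C$, both minimal values are at most $L^{-2}$.

Suppose that this happens and that $\mathcal F_{b_*a_*}$ holds. By the
choice of $L$,
$$
c_{(o,b_*)}+d_0(b_*,a_*)+c_{(a_*,o)}
\le2\log\frac1\eta-(4+\kappa-5\eps)\log L<0 .
$$
In the full network, the residual graph of $M_0$ then contains a closed
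walk of negative length, so $M_0$ is not optimal there. Hence $M$ uses a
deleted arc, which means that it has a monomer in $\Lambda_{2L}$. By
Theorem~\ref{th:identity} and \eqref{eq:average},
$$
CL^2\rho\ \ge\ \PP(M\text{ has a monomer in }\Lambda_{2L})
\ \ge\ (\log L)^{-C}L^{-(1+\eps)\kappa/4}.
$$
This implies \eqref{eq:goal} for small $\eta$, and completes the proof of
Theorem~\ref{th:main}. \qed

\section{Further Results and Remarks}\label{sec:further}

\subsection{The square lattice, the honeycomb lattice and band matrices}

\begin{coro}\label{co:examples}
Under (\ref{A1}), one has $\im f(i\eta)\ge\eta^{-\delta}$ for all small
$\eta>0$ in each of the following cases:
\begin{enumerate}
\item the nearest-neighbor model on the square lattice, with $n$ odd and
$\delta<(64\pi n^2+2)^{-1}$. The horizontal and vertical edges may have
different variances;
\item the nearest-neighbor model on the honeycomb lattice with equal
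variances, with $n\notin3\Z$ and $\delta<(32\pi n^2+2)^{-1}$;
\item the band matrix with $n=1$ and $\sigma^2=1_{\{0,\dots,W-1\}^2}$,
with $W$ even and $\delta<\delta_0$.
\end{enumerate}
\end{coro}

\begin{proof}
We apply Corollary~\ref{co:sym}. For the square lattice, $\sigma^2$ is
supported by $\{0,1\}^2$ and invariant under $v\mapsto(1,1)-v$. So
$v_*=(\frac12,\frac12)$ and $\Theta=4n^2$. For the honeycomb lattice, the
support is $\{(0,0),(1,0),(0,1)\}$, which is permuted by
$(v_1,v_2)\mapsto(1-v_1-v_2,v_1)$. So $v_*=(\frac13,\frac13)$ and
$\Theta=2n^2$. In the third case we use $v\mapsto(W-1,W-1)-v$.
\end{proof}

\subsection{The integrated density of states}

\begin{coro}
Under the assumptions of Corollary~\ref{co:sym}, let $0<\delta<\delta_0$.
For every small $\eta$, there exists $E\in[\eta,\sqrt\eta\,]$ such that
$\nu([-E,E])>E^{1-\delta}$. In particular, $\nu$ has no bounded density
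in any neighborhood of zero, and the integrated density of states is not
H\"older continuous at zero of any order larger than $1-\delta_0$.
\end{coro}

\begin{proof}
We have
$$
\im f(i\eta)=\int_0^\infty\nu([-E,E])\,\frac{2\eta E}{(E^2+\eta^2)^2}\,dE .
$$
If there were no such $E$, the intervals $[0,\eta]$, $[\eta,\sqrt\eta\,]$
and $[\sqrt\eta,\infty)$ would contribute at most $\eta^{-\delta}$,
$2\eta^{-\delta}$ and $1$. This contradicts Corollary~\ref{co:sym},
applied with an exponent in $(\delta,\delta_0)$.
\end{proof}

\subsection{Mixtures of Gaussian entries}
Theorem~\ref{th:main} remains true if each $X_{ab}$ is multiplied by a
positive variable $V_{ab}$. Here the $V_{ab}$ are i.i.d., independent of
the $X_{ab}$, and satisfy $\E(V_{ab}^\gamma+V_{ab}^{-\gamma})<\infty$ for
some $\gamma>0$.

Indeed, Theorem~\ref{th:identity} applies conditionally on $(V_{ab})$,
with variances $s_{ab}V_{ab}^2$. The costs are still independent, with a
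translation invariant law and exponential tails. One takes for $K$ a
larger multiple of $\log L$ and increases $j_*$ accordingly. The error
$CL^{-\eps}$ in the proof of Corollary~\ref{co:typical} becomes another
negative power of $L$. The integration by parts of Step 2 and the change
of measure of Step 3 act on the variables $\xi_e$ only, and are
unchanged.

\subsection{What remains open}
According to \eqref{eq:gade}, Corollary~\ref{co:examples} should hold for
every $\delta<1$. Our value $\delta_0$ comes from the deterministic shift
used in Step 3, and the argument gives neither the exponent $2/3$ nor an
upper bound. It also does not cover real Gaussian entries, or the square
lattice with $n$ even, where symmetry places the winding vector at an
integer point.

\begin{thebibliography}{99}

\bibitem{AMO93}
R.~K. Ahuja, T.~L. Magnanti and J.~B. Orlin,
\emph{Network Flows: Theory, Algorithms, and Applications},
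Prentice Hall, 1993.

\bibitem{CSS26}
S.~Caracciolo, G.~Sicuro and A.~Sportiello,
Spanning trees in the assignment problem: two theorems and two
conjectures, arXiv:2608.22308, 2026.

\bibitem{CT26}
N.~Chandgotia and A.~Thorat,
Finitely dependent processes on subshifts, arXiv:2605.02226, 2026.

\bibitem{Dys53}
F.~J. Dyson, The dynamics of a disordered linear chain,
\emph{Phys. Rev.} 92 (1953), 1331--1338.

\bibitem{Gad93}
R.~Gade, Anderson localization for sublattice models,
\emph{Nucl. Phys. B} 398 (1993), 499--515.

\bibitem{GW91}
R.~Gade and F.~Wegner, The $n=0$ replica limit of $U(n)$ and $U(n)/SO(n)$
models, \emph{Nucl. Phys. B} 360 (1991), 213--218.

\bibitem{GS18}
G.~M. Graf and J.~Shapiro, The bulk-edge correspondence for disordered
chiral chains, \emph{Comm. Math. Phys.} 363 (2018), 829--846.

\bibitem{KN03}
F.~Klopp and S.~Nakamura, A note on Anderson localization for the random
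hopping model, \emph{J. Math. Phys.} 44 (2003), 4975--4980.

\bibitem{KOPM12}
E.~J. K\"onig, P.~M. Ostrovsky, I.~V. Protopopov and A.~D. Mirlin,
Metal-insulator transition in two-dimensional random fermion systems of
chiral symmetry classes, \emph{Phys. Rev. B} 85 (2012), 195130.

\bibitem{KV17}
M.~Kotowski and B.~Vir\'ag, Dyson's spike for random Schroedinger
operators and Novikov--Shubin invariants of groups,
\emph{Comm. Math. Phys.} 352 (2017), 905--933.

\bibitem{LSM61}
E.~Lieb, T.~Schultz and D.~Mattis, Two soluble models of an
antiferromagnetic chain, \emph{Ann. Physics} 16 (1961), 407--466.

\bibitem{MS77}
O.~A. McBryan and T.~Spencer, On the decay of correlations in
$SO(n)$-symmetric ferromagnets, \emph{Comm. Math. Phys.} 53 (1977),
299--302.

\bibitem{MHSP14}
I.~Mondragon-Shem, T.~L. Hughes, J.~Song and E.~Prodan, Topological
criticality in the chiral-symmetric AIII class at strong disorder,
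\emph{Phys. Rev. Lett.} 113 (2014), 046802.

\bibitem{Mor26}
G.~Mordant, A central limit theorem for the random assignment problem,
arXiv:2608.05123, 2026.

\bibitem{MDH02}
O.~Motrunich, K.~Damle and D.~A. Huse, Particle-hole symmetric
localization in two dimensions, \emph{Phys. Rev. B} 65 (2002), 064206.

\bibitem{MRF03}
C.~Mudry, S.~Ryu and A.~Furusaki, Density of states for the $\pi$-flux
state with bipartite real random hopping only: a weak disorder approach,
\emph{Phys. Rev. B} 67 (2003), 064202.

\bibitem{NP95}
C.~M. Newman and M.~S.~T. Piza, Divergence of shape fluctuations in two
dimensions, \emph{Ann. Probab.} 23 (1995), 977--1005.

\bibitem{Nua06}
D.~Nualart, \emph{The Malliavin Calculus and Related Topics}, second
edition, Springer, 2006.

\bibitem{Weg79}
F.~Wegner, Disordered system with $n$ orbitals per site: $n=\infty$
limit, \emph{Phys. Rev. B} 19 (1979), 783--792.

\bibitem{Weg81}
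F.~Wegner, Bounds on the density of states in disordered systems,
\emph{Z. Phys. B} 44 (1981), 9--15.

\end{thebibliography}

\end{document}
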